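\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}
\newcommand{\Gs}{\mathsf G}\newcommand{\Ks}{\mathsf K}
\newcommand{\bs}{\mathsf b}\newcommand{\ws}{\mathsf w}\newcommand{\es}{\mathsf e}
\newcommand{\B}{\mathcal B}\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\title{Minimal bipartite dimers and their Gibbs measures:\\ a complete classification beyond quadrilaterals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all Gibbs measures, with no invariance assumption, of the dimer model on a periodic minimal graph whose Newton polygon has at least five corners, for arbitrary positive periodic weights. The extremal ones are the liquid and gaseous measures of Kenyon, Okounkov and Sheffield, and the Dirac masses obtained from a solid phase by switching any set of parallel zig-zag paths. This is an Aizenman--Higuchi theorem for dimers. The condition on the polygon is sharp: for triangles and quadrilaterals the statement fails, whatever the weights. For every polygon, we show that an extremal Gibbs measure is liquid or gaseous unless its height function is asymptotically frozen along a sequence of scales.
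\end{abstract}

\section{Introduction}

This paper starts from the work of Boutillier, Cimasoni and de Tili\`ere~\cite{BCdT} on dimers on minimal graphs. On a periodic minimal graph, Fock's weights~\cite{Fock} account for all positive periodic weights. The ergodic Gibbs measures were classified by Sheffield~\cite{She} and by Kenyon, Okounkov and Sheffield~\cite{KOS}: there is exactly one, denoted by~$\PP_c$, for each point~$c$ in the interior~$N^\circ$ of the Newton polygon~$N$. In~\cite{BCdT}, these liquid and gaseous measures are given by local formulas and parametrized by one half of an M-curve. Section~5.1 of that article then asks whether the classification survives without periodicity.

Periodicity is assumed twice in this theory: for the weighted graph, and for the measure. We are concerned with the second assumption. The Gibbs measures met in practice are local limits of Boltzmann measures on large domains, and nothing forces them to be translation invariant. The basic question is therefore: \emph{what are all the Gibbs measures of a periodic dimer model?}

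For the planar Ising model, Aizenman~\cite{Aiz} and Higuchi~\cite{Hig} proved that every Gibbs measure is translation invariant. For dimers, the closest earlier results identify the local limit at a regular point of a limit shape. Aggarwal~\cite{Agg} did this for uniform lozenge tilings of general domains, confirming a prediction of~\cite{CKP}; see also Laslier~\cite{Las}. For periodic weights, it was done on Aztec diamonds~\cite{BB} and, for arbitrary Newton polygons, on astroidal zig-zag graphs~\cite{BBG}. These results do not cover an arbitrary Gibbs measure. Its height function need not have a limit shape, and it may look frozen at large scales while being random at small ones.

It turns out that the answer is governed by the number~$r$ of corners of~$N$. Each corner~$c$ corresponds to a periodic dimer configuration~$M_c$, a solid phase. If~$c$ and~$c'$ are adjacent corners, then~$M_c$ and~$M_{c'}$ differ along a family of disjoint, parallel, bi-infinite zig-zag paths. We call a dimer configuration \emph{laminated} if it is contained in~$M_c\cup M_{c'}$ for two adjacent corners. In other words, it is obtained from~$M_c$ by switching an arbitrary subset of these paths.

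\begin{thm}\label{thm:main}
Consider the dimer model on a periodic minimal graph with positive periodic edge-weights. If~$r\ge5$, the extremal Gibbs measures are exactly
\begin{itemize}
\item[(i)] the measures~$\PP_c$ with~$c\in N^\circ$;
\item[(ii)] the Dirac masses at laminated configurations.
\end{itemize}
If~$r\le4$, there are other extremal Gibbs measures, for every choice of weights.
\end{thm}

Every convex lattice polygon is the Newton polygon of a minimal graph~\cite{GK}. A classical example with~$r=6$ is the graph encoding spanning trees of the triangular lattice. Since every Gibbs measure is a mixture of extremal ones, we obtain the following.

\begin{cor}
Assume that~$r\ge5$. A Gibbs measure that does not charge the set of laminated configurations is translation invariant, and is a mixture of the measures~$\PP_c$. Moreover, any local limit of Boltzmann measures on finite subgraphs, around points whose distance to the boundary tends to infinity, is a mixture of the measures in~(i) and~(ii). No limit shape is required.
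\end{cor}

Part of the result holds for all polygons. A \emph{blow-down} of a Gibbs measure is a subsequential large-scale limit of its mean height function, see Section~\ref{sub:blow}. A face is \emph{flippable} if every other edge of its boundary is a dimer.

\begin{thm}\label{thm:all}
Let~$r$ be arbitrary, and let~$\mu$ be an extremal Gibbs measure that is not of the form~$\PP_c$ with~$c\in N^\circ$.
\begin{enumerate}
\item The measure~$\mu$ has a blow-down whose slope lies almost everywhere on the boundary of the Newton polygon, and flippable faces almost surely have lower density zero.
\item If~$r=4$, then either~$\mu$ is the Dirac mass at a laminated configuration, or one of the two saddle cones~\eqref{eq:saddle} is a blow-down of~$\mu$.
\end{enumerate}
\end{thm}

Let us indicate where the number five comes from. Along a ray on which the height increases at the maximal possible rate, the Lipschitz constraint bounds the whole surface from below. A ray of maximal decrease bounds it from above. The two bounds are compatible only if the corresponding sides of~$N$ intersect. A frozen saddle needs two disjoint sides that both meet two other disjoint sides, or a degenerate version of this picture. This is impossible when~$r\ge5$.

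The rest of the proof passes from a flat blow-down, which only controls heights up to~$o(n)$ at scale~$n$, to exact statements about the measure. We first bound the inverse Kasteleyn matrix sharply at the exponential scale. This uses the exchange of paths between two dimer configurations, a device in the spirit of Sheffield's cluster swapping~\cite{She}. We then view the probability of a pattern as a bounded function of its position. Gelfand's spectral radius formula and the Harnack property of the spectral curve confine its Fourier spectrum to a very small set.

\subsubsection*{Outline of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} collects the background on periodic minimal graphs and introduces blow-downs.
\item In Section~\ref{sec:entire}, we show that every extremal Gibbs measure has a planar or frozen blow-down, which is flat when~$r\ge5$.
\item Section~\ref{sec:monomer} bounds the inverse Kasteleyn matrix near a flat blow-down.
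\item In Section~\ref{sec:spectral}, we identify the Gibbs measures with a flat blow-down.
\item Section~\ref{sec:end} completes the proofs, including the sharpness of the condition~$r\ge5$, and lists what remains open.
\end{itemize}

\section{Dimers on periodic minimal graphs}\label{sec:prelim}

We fix our conventions in Section~\ref{sub:height} and describe the boundary of the Newton polygon in Section~\ref{sub:boundary}. Section~\ref{sub:KOS} states the results we use from the literature, and Section~\ref{sub:blow} defines blow-downs.

\subsection{Currents and height functions}\label{sub:height}

Throughout, $\Gs$ is a~$\ZZ^2$-periodic bipartite planar graph which is \emph{minimal}: its train-tracks do not self-intersect, and no two of them cross twice in the same direction. We set~$\Gs_1=\Gs/\ZZ^2$, and fix positive periodic weights~$\nu$ and a real periodic Kasteleyn operator~$\Ks$. In vector expressions such as~$\bs-\ws$, a vertex or a face stands for the element of~$\ZZ^2$ indexing its fundamental domain. The characteristic polynomial is~$P(\zeta)=\det\Ks(\zeta)$, where~$\Ks(\zeta)_{\ws,\bs}=\sum_{x\in\ZZ^2}\Ks_{\ws,\bs+x}\zeta^x$. Its Newton polygon~$N$ is assumed to have positive area.

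Dimer configurations are also called \emph{matchings}. A \emph{Gibbs measure} is a probability measure on matchings of~$\Gs$ under which the conditional law in any finite set of edges, given the rest, is proportional to the product of the weights. Every Gibbs measure is a mixture of extremal ones. An extremal measure~$\mu$ is tail trivial. For~$\mu$-almost every~$\omega$, it is the limit of the Boltzmann measures on large boxes with boundary condition~$\omega$; see~\cite[Chapter~7]{Geo}.

The \emph{current} of a fractional matching~$p$ of~$\Gs_1$ is~$\sum_{\ws\bs}p(\ws\bs)(\bs-\ws)$. The set of currents is~$N$. View a matching~$M$ as a unit flow from white to black vertices, and subtract a fixed periodic flow with the same divergence and zero current. The \emph{height function}~$h_M$ is the function on faces that increases by the resulting flux when one crosses the flow from right to left. A periodic matching of current~$c$ has height~$u_c+O(1)$, where
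\[
u_c(x)=c_1x_2-c_2x_1 .
\]
Accordingly, the \emph{current} of a Lipschitz function~$u$ is~$\nabla^\perp u=(\partial_2u,-\partial_1u)$.

We normalize height functions so that their differences are integer-valued. The maximum and the minimum of two height functions are height functions. Rounding the height of a fractional matching shows that for every~$c\in N$, some matching has height~$u_c+O(1)$, uniformly in~$c$.

Given a matching~$M$, orient its edges from white to black and all other edges from black to white. Paths following this orientation are called \emph{$M$-directed}. The components of~$M\triangle M'$ are~$M$-directed. They are the level lines of~$h_M-h_{M'}$, with the larger values on their left.

\subsection{The boundary of the Newton polygon}\label{sub:boundary}

We use two standard facts about minimal graphs.
\begin{itemize}
\item[(B1)] Each corner~$c$ of~$N$ is the current of a unique matching~$M_c$ of~$\Gs_1$. If~$E=[c,c']$ is a side, then~$M_c\triangle M_{c'}$ lifts to the disjoint union of the bi-infinite zig-zag paths associated with~$E$. Every matching of~$\Gs_1$ with current in~$E$ is contained in~$M_c\cup M_{c'}$. See~\cite[Section~3.4]{Gul} and~\cite[Section~4.7]{Bro}.
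\item[(B2)] Every edge belongs to some~$M_c$, and every~$M_c$ contains an edge which belongs to no other corner matching.
\end{itemize}
Fact~(B2) follows from the description of the solid phases in~\cite[Section~4.4]{BCdT}: an edge belongs to~$M_c$ exactly when~$c$ lies in the cyclic interval between its two train-tracks. Crossing train-tracks are not parallel, so this interval contains a corner. Two train-tracks associated with the sides meeting at~$c$ have non-zero algebraic intersection number, so they cross at an edge whose interval contains no corner but~$c$.

For a side~$E=[c,c']$, let~$d_E$ be a primitive vector along~$E$ and~$n_E$ an inner normal. Let~$\D_E$ be the set of edges outside~$M_c\cup M_{c'}$.

\begin{lem}\label{lem:defect}
Let~$E=[c,c']$ be a side of~$N$.
\begin{enumerate}
\item There is a periodic function~$\psi$ on vertices such that~$\eps_E(\ws\bs)=n_E\cdot(\bs-\ws)+\psi(\ws)-\psi(\bs)$ is non-negative, and positive exactly on~$\D_E$.
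\item Each edge of~$\D_E$ is crossed by a periodic dual path of direction~$d_E$ which only crosses edges of~$\D_E$, all with their white endpoint on the same side. For every matching~$M$, the function~$h_M-h_{M_c}$ is monotone along this path, and its variation counts the dimers crossed.
\item A matching contained in~$M_c\cup M_{c'}$ admits no finite modification.
\end{enumerate}
\end{lem}

\begin{proof}
Minimize~$n_E\cdot{}$current over the fractional matchings of~$\Gs_1$. By~(B1), the minimizers use precisely the edges outside~$\D_E$. The first point is then linear programming duality with strict complementary slackness.

The alternating sum of~$\eps_E$ around each face vanishes. Hence~$\eps_E$ is a non-negative circulation on the dual of~$\Gs_1$, and decomposes into directed dual cycles. The flux through such a cycle is an affine function of the current. It is non-negative on~$N$, zero on~$E$, and not identically zero by~(B2). The homology class of the cycle is therefore a non-zero multiple of~$d_E$, which gives the second point.

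Finally, a finite modification preserves the sum of~$\eps_E$ over the dimers involved. It thus stays in~$M_c\cup M_{c'}$, which contains no cycle.
\end{proof}

Following such dual paths for two adjacent sides gives the Lipschitz bound
\begin{equation}\label{eq:lip}
h_M(y)-h_M(x)\le\max_{c\in N}u_c(y-x)+O(1).
\end{equation}

\subsection{Surface tension and ergodic measures}\label{sub:KOS}

Let~$\sigma\colon N\to\RR$ be the surface tension, that is, the Legendre dual of the Ronkin function of~$P$. Let~$\B(c)$ be its subdifferential at~$c$. A current is \emph{regular} if it lies in~$N^\circ\setminus\ZZ^2$. We use the following results of~\cite{KOS,KO,She}.
\begin{itemize}
\item[(K1)] The function~$\sigma$ is continuous and convex on~$N$, and strictly convex on~$N^\circ$. At regular currents it is analytic, with positive definite Hessian.
\item[(K2)] The set~$\B(c)$ is empty, a point, or the closure of a component of the complement of the amoeba. For~$c\in\partial N$, it is non-empty if~$c$ is a corner and empty if~$c\notin\ZZ^2$.
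\item[(K3)] The spectral curve is Harnack. Thus~$P$ has at most two zeros on each torus~$\log|\zeta|=B$, and these are real if~$B$ belongs to a set~$\B(c)$ with more than one point. The one-variable polynomials attached to the sides of~$N$ have real roots.
\item[(K4)] For~$c\in N^\circ$, there is a unique ergodic Gibbs measure~$\PP_c$ of current~$c$, and it is mixing. For each~$B\in\RR^2$, Fourier inversion on the torus~$\log|\zeta|=B$ gives a translation invariant inverse~$A^B$ of~$\Ks$ with~$|A^B(\bs,\ws)|\le Ce^{B\cdot(\bs-\ws)}$.
\end{itemize}
Let~$\C_c$ be the closed tangent cone of~$N$ at~$c$, and set
\[
\kappa_c(v)=\sup_{B\in\B(c)}B\cdot v,\qquad\sup\emptyset=-\infty .
\]
If~$\B(c)\ne\emptyset$, then~$\kappa_c$ is finite exactly on~$\C_c$. By convexity, for every non-zero~$v$ in the interior~$\C_c^\circ$ we have
\begin{equation}\label{eq:kappa}
\kappa_c(v)=\lim_{t\downarrow0}\nabla\sigma(c+tv)\cdot v .
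\end{equation}

We also need the variational principle, proved in~\cite{CKP} for dominoes and in~\cite{Kuc} for periodic graphs; see also~\cite[Chapter~7]{She}. Let~$Q$ be a rectangle. A \emph{free matching} of~$nQ$ is a set of edges touching~$nQ$ which covers each vertex of~$nQ$ exactly once. Its \emph{boundary condition} is the set of its edges leaving~$nQ$.
\begin{itemize}
\item[(VP)] Let~$u$ have current in~$N$. Consider realizable boundary conditions whose rescaled heights converge to~$u|_{\partial Q}$. The total weight of the free matchings with this boundary condition and with rescaled height~$\eps$-close to~$u$ is~$\exp(-n^2\int_Q\sigma(\nabla^\perp u)+o(n^2))$, as~$n\to\infty$ and then~$\eps\to0$.
\end{itemize}
There are~$e^{O(n)}$ boundary conditions. The upper bound in~(VP) therefore persists when one sums over them. It also persists in the presence of two unmatched vertices, as one sees by cutting~$Q$ along lines through these vertices.

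\subsection{Blow-downs}\label{sub:blow}

Let~$\mu$ be an extremal Gibbs measure, and let~$\bar h(x)$ be the expectation of~$h(x)-h(0)$. A \emph{blow-down} of~$\mu$ is a locally uniform limit~$u$ of~$\bar h(n\,\cdot)/n$ along a sequence~$n\to\infty$. By~\eqref{eq:lip}, blow-downs form a non-empty compact set, and their currents lie in~$N$. This set is invariant under the scalings~$u\mapsto u_R=u(R\,\cdot)/R$.

\begin{lem}\label{lem:blow}
We have~$\operatorname{Var}_\mu(h(x)-h(y))\le C(1+|x-y|)$. Along the sequence defining a blow-down~$u$, the rescaled height function converges to~$u$ in probability, locally uniformly. Moreover, $u$ minimizes~$\int_Q\sigma(\nabla^\perp u)$ for its own boundary values in every rectangle~$Q$.
\end{lem}

\begin{proof}
Superpose two independent matchings of a finite box with the same boundary condition. Given the resulting loops, their orientations are independent and uniform. At most~$C(1+|x-y|)$ loops separate~$x$ from~$y$, which gives the variance bound in finite volume. It passes to~$\mu$, which is a limit of such measures. Convergence in probability follows from Chebyshev's inequality and~\eqref{eq:lip}. Minimality follows by conditioning on the outside of~$nQ$ and applying~(VP).
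\end{proof}

We call~$u$ \emph{flat} if~$u=u_c$ with~$c\in N^\circ$, or if its current lies almost everywhere in a single side of~$N$.

\section{Entire solutions of the limit shape equation}\label{sec:entire}

In this section, we find a blow-down of a very simple form. Section~\ref{sub:saddles} shows that a blow-down which recurs under scaling has no curvature. Section~\ref{sub:rays} then classifies such functions. Related regularity results for minimizers are due to De Silva and Savin~\cite{DS}, who also exploit the fact that tangent planes cut a solution into four pieces. We give a direct argument adapted to entire solutions.

It is convenient here to use gradients instead of currents. Let~$\Delta$ be the corresponding quarter-turn of~$N$, and regard~$\sigma$ as a function on~$\Delta$. Set~$s(\xi)=\max_{p\in\Delta}p\cdot\xi$, and let~$F(\xi)$ be the side or corner where this maximum is attained. If~$r=4$ and~$p_1,\dots,p_4$ are the corners of~$\Delta$ in cyclic order, we define the \emph{saddle cone}
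\begin{equation}\label{eq:saddle}
\max\bigl(\min(p_1\!\cdot\! x,p_2\!\cdot\! x),\min(p_3\!\cdot\! x,p_4\!\cdot\! x)\bigr)
=\min\bigl(\max(p_2\!\cdot\! x,p_3\!\cdot\! x),\max(p_4\!\cdot\! x,p_1\!\cdot\! x)\bigr).
\end{equation}
The two sides agree because the corners with~$p_i\cdot x\ge t$ always form a cyclic interval. Shifting the labels by one gives a second saddle cone.

\begin{prop}\label{prop:flat}
Every extremal Gibbs measure has a blow-down~$v$ which is either linear with gradient in~$\Delta^\circ$, or has gradient in~$\partial\Delta$ almost everywhere. If~$r\ge5$, then~$v$ is flat. If~$r=4$, then~$v$ is flat or a saddle cone.
\end{prop}

\subsection{Counting saddles}\label{sub:saddles}

A \emph{touching slope} of~$v$ at~$x$ is the gradient at~$x$ of a~$C^2$ function~$\phi$ touching~$v$ locally from above or below at~$x$. A \emph{solution} is a function~$v$ on~$\RR^2$, with gradient in~$\Delta$, such that
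\[
\operatorname{tr}\bigl(D^2\sigma(\nabla\phi)D^2\phi\bigr)(x)\ge0\qquad(\text{resp.}\le0)
\]
whenever~$\phi$ touches~$v$ from above (resp.\ below) at~$x$ with a regular slope. Solutions are stable under scaling, translation and locally uniform limits.

Blow-downs are solutions. Indeed, if the first inequality failed, we could make the contact strict and replace~$v$ by~$\min(v,\phi-\eps)$ near~$x$. By convexity, this would lower the energy. The second inequality is symmetric.

\begin{lem}\label{lem:reg}
Let~$v$ be a solution and~$q$ a regular slope. Then~$v-q\cdot x$ satisfies the maximum and minimum principles on bounded domains. If~$q$ is a touching slope at~$x_0$, then~$v$ is smooth near~$x_0$.
\end{lem}

\begin{proof}
If the first claim failed, a paraboloid~$q\cdot x\mp\eps|x|^2$ would violate the definition of a solution. For the second, any blow-up of~$v$ at~$x_0$ is a solution lying on one side of~$q\cdot x$ and touching it. Hopf's barrier can be chosen with arbitrarily small gradient, so the strong maximum principle applies, and the blow-up equals~$q\cdot x$.

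We now use Savin's theorem~\cite[Theorem~1.1]{Sav}. It concerns elliptic equations that are smooth and uniformly elliptic near the zero solution: a viscosity solution with small enough supremum norm in the unit ball is small in~$C^{2,\alpha}$ in the half ball. We apply it to a rescaling of~$v-q\cdot x$, and conclude by Schauder theory.
\end{proof}

The next lemma is an analogue of the Denjoy--Carleman--Ahlfors theorem. Its proof uses the sliding paraboloids of~\cite{Sav}.

\begin{lem}\label{lem:tracts}
Let~$v$ be a solution, $q$ a regular slope and~$w=v-q\cdot x$. There is a bound on the size of any family of pairwise disjoint sets, each of which is a connected component of some set~$\{w>t\}$. The same holds for sublevel sets.
\end{lem}

\begin{proof}
Let~$U$ be a component of~$\{w>t\}$. Set~$f=(w-t)\mathbf 1_U$ and~$m(R)=\max_{|x|\le R}f$. Call~$R$ \emph{thin} if~$U$ has area at most~$\delta R^2$ in the disc~$\{|x|<4R\}$. We claim that for~$\delta$ small enough, independently of~$U$, every thin~$R$ satisfies~$m(2R)\ge8m(R)$.

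Since~$f$ is Lipschitz, thinness gives~$m(2R)\le C\sqrt\delta R$. Suppose that~$f(x_0)>m(2R)/8$ with~$|x_0|\le R$, and set~$a=2m(2R)/R^2$. For~$|y-x_0|<R/10$, the function~$f(x)-a|x-y|^2$ is positive at~$x_0$ and negative on~$\{|x|=2R\}$. Its maximum over this disc is therefore attained at an interior point~$x\in U$.

The touching slope at~$x$ is~$q+O(\sqrt\delta)$, so~$v$ is smooth near~$x$. We have~$D^2v(x)\le2a$, and the equation then gives~$|D^2v(x)|\le Ca$. Thus the map~$x\mapsto y=x-\nabla w(x)/2a$ has bounded Jacobian on the set of contact points, and sends this set onto a disc of radius~$R/10$. The contact set has area at least~$R^2/C$, which contradicts thinness. The claim follows.

The function~$m$ is non-decreasing, eventually positive, and~$O(R)$. Hence at most~$J/3+O(1)$ of the scales~$2,4,\dots,2^J$ are thin for~$U$. Given~$k$ disjoint components, there is thus a scale which is thin for at most half of them. Comparing areas gives~$k\delta/2\le16\pi$.
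\end{proof}

A solution~$v$ is \emph{recurrent} if~$v_{R_i}\to v$ for some sequence~$R_i\to\infty$.

\begin{lem}\label{lem:rec}
A recurrent solution has only countably many touching slopes in~$\Delta^\circ$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:reg}, it suffices to show that~$D^2v=0$ on the open set where~$v$ is smooth with regular gradient. If not, the equation gives an open set on which~$\det D^2v<0$. There, the function~$v-x\cdot\nabla v$ has gradient~$-D^2v\,x$, so it is not identically zero. Choose~$x_0$ in this set such that~$w=v-\nabla v(x_0)\cdot x$ takes a value~$t\ne0$ at~$x_0$. By symmetry, assume that~$t>0$.

Take two short segments~$\gamma_\pm$ crossing at~$x_0$ along the principal directions. For some~$\eps\in(0,t/4)$, we have~$\pm(w-t)\ge0$ on~$\gamma_\pm$, and~$\pm(w-t)>3\eps$ at its endpoints. For~$R=R_i$ large, these inequalities hold for~$w/R$ on~$R\gamma_\pm$ up to an error less than~$\eps$.

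The endpoints of~$R\gamma_+$ lie in components~$U_i,U_i'$ of~$\{w>(t+\eps)R\}$, and these are distinct. Otherwise, we could complete~$R\gamma_+$ to a closed curve on which~$w>(t-\eps)R$ and which crosses~$R\gamma_-$ exactly once. This curve would surround an endpoint of~$R\gamma_-$, contradicting the minimum principle. On the other hand, $U_i$ and~$U_i'$ lie in the same component of~$\{w>(t-\eps)R\}$.

Pass to a subsequence with~$(t-\eps)R_{i+1}>(t+\eps)R_i$. Then each set from an earlier pair either contains both~$U_i$ and~$U_i'$, or is disjoint from both. By induction, the first~$k$ pairs contain~$k+1$ pairwise disjoint sets. This contradicts Lemma~\ref{lem:tracts}.
\end{proof}

\subsection{Extremal rays}\label{sub:rays}

We say that~$v$ has a \emph{forward ray} at~$x$ in the direction~$\xi\ne0$ if~$v(x+t\xi)=v(x)+ts(\xi)$ for all~$t>0$. It has a \emph{backward ray} if~$v(x-t\xi)=v(x)-ts(\xi)$ for all~$t>0$. Letting~$t\to\infty$ in the Lipschitz bound~$v(z)-v(y)\le s(z-y)$ gives, respectively,
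\begin{equation}\label{eq:bus}
v(y)\ge v(x)+\min_{p\in F(\xi)}p\cdot(y-x),\qquad
v(y)\le v(x)+\max_{p\in F(\xi)}p\cdot(y-x)
\end{equation}
for all~$y\in\RR^2$. Consider a forward ray of direction~$\xi$ and a backward ray of direction~$\xi'$, based at any two points. By~\eqref{eq:bus}, no linear form strictly separates~$F(\xi)$ from~$F(\xi')$. Hence
\begin{equation}\label{eq:meet}
F(\xi)\cap F(\xi')\ne\emptyset .
\end{equation}

\begin{lem}\label{lem:rigid}
Let~$v$ have gradient in~$\Delta$, and assume that the set~$\mathcal G$ of its touching slopes in~$\Delta^\circ$ is countable. Then either~$v$ is affine with gradient in~$\Delta^\circ$, or~$v$ has a forward and a backward ray at every point.
\end{lem}

\begin{proof}
Let~$\Omega$ be the set of points where one of the two rays is missing. We first show that near each~$x_0\in\Omega$, the function~$v$ is affine with gradient in~$\Delta^\circ$. In particular, $\Omega$ is open.

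Suppose, say, that there is no forward ray at~$x_0$. By compactness, $v(x_0+z)-v(x_0)<s(z)$ on some circle~$|z|=R$. Choose a smooth, uniformly convex body~$\Delta'\subset\Delta^\circ$ close to~$\Delta$ whose boundary avoids~$\mathcal G$, and let~$s'$ be its support function. For~$y$ near~$x_0$, we still have~$v(y+z)-v(y)<s'(z)$ on this circle. Since~$\nabla s'$ takes values in~$\partial\Delta'$, the function~$v(y+z)-s'(z)$ has no local maximum with~$z\ne0$. Its maximum on the disc is therefore at~$z=0$. Thus~$\nabla v\in\Delta'$ near~$x_0$, and all touching slopes there belong to~$\mathcal G$.

Suppose that~$v$ is not affine on a segment~$I$ near~$x_0$, of unit direction~$e$. Then, for~$a$ in an open interval, the function~$v-a\,x\cdot e$ takes on~$I$ a value above, or below, both endpoint values. Choose~$a\notin\mathcal G\cdot e$. For~$K$ large, a vertical translate of~$a\,x\cdot e\pm K\operatorname{dist}(x,I+\RR e)^2$ touches~$v$ near~$I$. Its slope~$p$ satisfies~$p\cdot e=a$, a contradiction. So~$v$ is affine near~$x_0$.

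Now assume that~$\Omega$ is neither empty nor the whole plane. Let~$W$ be a component of~$\Omega$, and let~$q\in\Delta^\circ$ be the gradient of~$v$ on it. For~$x\in\partial W$, the two rays at~$x$ form a broken line~$\gamma_x$ disjoint from~$\Omega$. By~\eqref{eq:meet}, their directions lie in the normal cone~$\mathcal N_p$ of some corner~$p$. The function~$v(y)-p\cdot y$ is constant on~$\gamma_x$.

Suppose that two points~$x\ne x'$ of~$\partial W$ give the same corner~$p$, and that~$W$ lies on the same side, say the left, of~$\gamma_x$ and of~$\gamma_{x'}$. Then neither point is strictly to the right of the other's line. This has two consequences: $x'-x\in\pm\mathcal N_p$, and the two lines meet. After exchanging~$x$ and~$x'$ if necessary, we get
\[
q\cdot(x'-x)=v(x')-v(x)=p\cdot(x'-x)=s(x'-x),
\]
which is impossible as~$q\in\Delta^\circ$. So~$\partial W$ is finite, and~$W$ is the complement of a finite set. This is absurd, since~$W$ is disjoint from~$\gamma_x$.
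\end{proof}

\begin{lem}\label{lem:five}
Let~$v$ have gradient in~$\Delta$, and a forward and a backward ray at every point. Then~$\nabla v\in\partial\Delta$ almost everywhere. If~$r\ge4$ and the gradient does not lie in a single side, then~$r=4$ and~$v$ differs from a saddle cone by a bounded function.
\end{lem}

\begin{proof}
At a point~$x$ of differentiability, the gradient belongs to the faces~$F_+$ and~$F_-$ of the forward and backward rays. This gives the first claim.

If~$r\ge4$, a set of points of~$\partial\Delta$ any two of which share a side is contained in a side. So assume that the gradients~$p$ at~$x$ and~$p'$ at~$x'$ lie in no common side. Let~$F_\pm\ni p$ and~$F'_\pm\ni p'$ be the faces of the rays. By~\eqref{eq:meet}, $F_+$ meets~$F_-'$ and~$F_-$ meets~$F_+'$. Hence all four faces are sides, and each of these two pairs consists of distinct adjacent sides.

Suppose that~$F_+\ne F_-$. Then~$p$ is their common corner, and~$F_-'$ and~$F_+'$ are attached to their other ends. As~$F_-'$ and~$F_+'$ both contain~$p'$, the chain~$F_-',F_+,F_-,F_+'$ closes up, so~$r=4$. The forward sides~$F_+,F_+'$ are then opposite, and so are the backward sides. By~\eqref{eq:bus} and~\eqref{eq:saddle}, $v$ is within a constant of a saddle cone. The case~$F_+'\ne F_-'$ is symmetric.

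It remains to exclude the case where~$F_+=F_-$ and~$F_+'=F_-'$. These two sides meet at a corner~$p_0$. The function~$w(y)=v(y)-p_0\cdot y$ is non-increasing in the directions of their outer normals, which we take as coordinate directions. It is constant on two crossing lines with these directions, through~$x$ and~$x'$. By monotonicity, it is constant on two opposite closed quadrants bounded by these lines. One of them contains~$x$, so~$\nabla w(x)=0$. Then~$p=p_0$ shares a side with~$p'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
The compact set of blow-downs contains a minimal closed subset invariant under scaling. Its elements are recurrent solutions. Apply Lemmas~\ref{lem:rec}, \ref{lem:rigid} and~\ref{lem:five} to one of them. A recurrent function at bounded distance from a cone is equal to that cone.
\end{proof}

\section{Bounds on the inverse Kasteleyn matrix}\label{sec:monomer}

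In this section and the next, $\mu$ is an extremal Gibbs measure with a flat blow-down~$u$, and~$n$ runs along the corresponding sequence. We state the main estimate in Section~\ref{sub:approx}. It is proved in Section~\ref{sub:exchange}, using the short alternating paths constructed in Section~\ref{sub:short}.

If the current of~$u$ lies in a side~$E$, we choose an oriented basis of~$\ZZ^2$ in which~$E$ is horizontal and~$N$ lies above it. In all cases, the current of~$u$ then has the form~$(c_1(x_2),c_2)$ with~$c_2$ constant.

\subsection{Finite approximations}\label{sub:approx}

A \emph{monomer} is an unmatched vertex. For a matching with monomers, we define the height function by cutting along horizontal half-lines issued from them.

\begin{lem}\label{lem:approx}
There are~$L_n\to\infty$ and matchings~$\omega_n$ of~$\Gs$ with the following properties. Let~$\Lambda_n$ be the subgraph spanned by the vertices of~$[-nL_n,nL_n]^2$ that~$\omega_n$ matches inside this box. Let~$\mu_n$ and~$Z_n$ be its Boltzmann measure and partition function, matchings being extended by~$\omega_n$.
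\begin{enumerate}
\item The measures~$\mu_n$ converge to~$\mu$.
\item Call a matching \emph{good} if its rescaled height is within~$1/L_n$ of~$u$ on~$[-L_n,L_n]^2$. For all~$\bs,\ws$ in the box of half the size, the matchings of~$\Lambda_n\setminus\{\bs,\ws\}$ that are not good have total weight at most~$e^{-n^{3/2}}Z_n$.
\end{enumerate}
\end{lem}

\begin{proof}
For~$\omega$ sampled from~$\mu$, the rescaled height converges to~$u$ in probability. For each fixed~$L$, the Boltzmann measure in~$[-nL,nL]^2$ with boundary condition~$\omega$ converges to~$\mu$ in probability. Choose~$\omega_n$ along which all these convergences hold.

In any square, $u$ is the unique minimizer with its boundary values. For an interior current, this follows from Jensen's inequality and~(K1). For a current in~$E$, the function~$u$ is extremal along horizontal lines, so it is the only admissible function. By~(VP), the second point holds for each fixed~$L$ and~$n$ large. Now let~$L_n$ grow slowly enough.
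\end{proof}

Let~$\Ks_n$ be the restriction of~$\Ks$ to~$\Lambda_n$, and~$Z_n(\bs,\ws)$ the partition function of~$\Lambda_n\setminus\{\bs,\ws\}$. By Kasteleyn theory~\cite{Ken}, $Z_n=|\det\Ks_n|$ and
\begin{equation}\label{eq:det}
\mu_n(\ws_1\bs_1,\dots,\ws_k\bs_k)=\Bigl(\prod_i\Ks_{\ws_i,\bs_i}\Bigr)\det_{i,j}\Ks_n^{-1}(\bs_i,\ws_j).
\end{equation}
Expanding a cofactor gives~$|\Ks_n^{-1}(\bs,\ws)|\le Z_n(\bs,\ws)/Z_n$. We define the upper semicontinuous function
\begin{equation}\label{eq:Gamma}
\Gamma(x,y)=\lim_{\rho\to0}\limsup_n\frac1n\log\max_{|\bs-nx|,\,|\ws-ny|\le\rho n}\frac{Z_n(\bs,\ws)}{Z_n}.
\end{equation}

\begin{prop}\label{prop:Gamma}
If~$u=u_c$ with~$c\in N^\circ$, then~$\Gamma(x,y)\le\kappa_c(x-y)$ for all~$x\ne y$. If the current of~$u$ lies in~$E$, let~$x_2>y_2$ and consider the horizontal strip between~$y$ and~$x$.
\begin{enumerate}
\item If the current is a constant~$c$ on this strip and~$x-y\in\C_c^\circ$, then~$\Gamma(x,y)\le\kappa_c(x-y)$.
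\item If the current is not constant on this strip, then~$\Gamma(x,y)=-\infty$.
\end{enumerate}
\end{prop}

\subsection{Short alternating paths}\label{sub:short}

Fix a regular current~$c'$ with~$c_2'>c_2$, and set~$H=u-u_{c'}$. Since~$\partial_1H=c_2'-c_2>0$, the level sets of~$H$ are Lipschitz graphs over the vertical axis. Write~$x\succ y$ if~$x_2>y_2$ and~$H(x)=H(y)$. If~$\bar c$ is the mean current of~$u$ on the strip between~$y$ and~$x$, this means that~$c'-\bar c$ is a positive multiple of~$x-y$.

We will use the following consequence of planarity. Let~$M$ and~$M'$ have rescaled heights within~$o(1)$ of~$u$ and~$u_{c'}$ in a horizontal strip. Let~$J$ be an interval such that the tube~$H^{-1}(J)$ contains no monomer in this strip. Then~$h_M-h_{M'}$ has a single-valued branch in the tube. Consider an integer~$k$ with~$k/n$ in the middle half of~$J$. The level line between the values~$k$ and~$k+1$ contains an~$M$-directed path crossing the strip from top to bottom, within distance~$o(n)$ of the rescaled curve~$\{H=k/n\}$. These \emph{crossing paths} are pairwise disjoint.

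\begin{lem}\label{lem:short}
There is a constant~$C$, depending only on~$\Gs$ and~$c'$, with the following property. Let~$x\succ y$. Let~$M=M_n$ be matchings with at most four monomers whose rescaled heights converge locally uniformly to~$u$. Suppose that~$\bs=nx+o(n)$ and~$\ws=ny+o(n)$ are a black and a white monomer, and that the other monomers stay at distance of order~$n$ from both. Then for large~$n$, there is an~$M$-directed path from~$\bs$ to~$\ws$ of length at most~$C(x_2-y_2)n$.
\end{lem}

\begin{proof}
By~(B2), there is a periodic fractional matching~$p$ which is positive on all edges. For a finite set~$S$ of black vertices with set of neighbours~$\partial S$, the difference~$|\partial S|-|S|$ is the total~$p$-weight of the edges leaving~$S\cup\partial S$. The isoperimetric inequality gives~$|\partial S|\ge|S|+a\sqrt{|S|}$. Here and below, $a$ denotes a positive constant.

Let~$\lambda>0$ be small, and let~$S_j$ be the set of black vertices reached from~$\bs$ by directed paths of length at most~$2j$. For~$j\le\lambda n$, all vertices of~$\partial S_j$ are matched, and their partners lie in~$S_{j+1}$. Hence~$|S_j|\ge aj^2$. So the set~$S$ of vertices reached from~$\bs$ in at most~$2\lambda n$ steps is connected, has at least~$a\lambda^2n^2$ elements, and lies within~$C\lambda n$ of~$nx$. The same holds, near~$ny$, for the set~$S'$ of vertices from which~$\ws$ is reached in at most~$2\lambda n$ steps.

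Replace~$c'$ by~$c'+(t,0)$, and hence~$H$ by~$H_t(z)=H(z)-tz_2$. Let~$I_t$ and~$I_t'$ be the convex hulls of~$H_t(S/n)$ and~$H_t(S'/n)$. By comparing areas, both have length at least~$a\lambda$. Their midpoints depend continuously on~$t$, and differ by~$-t(x_2-y_2)+O(\lambda)$. They therefore coincide for some~$t=O(\lambda/(x_2-y_2))$. For this~$t$, choose an interval~$J\subset I_t\cap I_t'$ of length at least~$a\lambda$ which avoids the values of~$H_t$ at the monomers.

Let~$M'$ be a matching with height~$u_{c'+(t,0)}+O(1)$. Consider the strip between~$y$ and~$x$, enlarged by~$O(\lambda)$ so as to contain~$S/n$ and~$S'/n$. It is crossed by at least~$|J|n/3$ crossing paths. They are disjoint, and lie in a tube with at most~$C|J|(x_2-y_2)n^2$ vertices. One of them thus has length at most~$C(x_2-y_2)n$.

The set~$S$ is connected and has points on both sides of this path. So the path meets~$S$ before it first reaches the middle of the strip. Likewise, it meets~$S'$ after its last visit to the middle. Concatenating with paths inside~$S$ and~$S'$ and erasing loops concludes the proof.
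\end{proof}

\subsection{Exchange with a free matching}\label{sub:exchange}

\begin{lem}\label{lem:exchange}
Let~$x\succ y$ and~$B=\nabla\sigma(c')$. Then~$\Gamma(x,y)\le B\cdot(x-y)$. Moreover, if~$z_2<y_2$, then~$\Gamma(x,z)\le B\cdot(x-y)+\Gamma(y,z)$.
\end{lem}

\begin{proof}
We use the weights~$\nu^B(\ws\bs)=\nu(\ws\bs)e^{B\cdot(\bs-\ws)}$, and mark the corresponding partition functions with a superscript. We have
\begin{equation}\label{eq:gauge}
Z_n^B(\bs,\ws)/Z_n^B=e^{-B\cdot(\bs-\ws)}Z_n(\bs,\ws)/Z_n .
\end{equation}
Let~$\bs=nx+o(n)$, and let~$\ws$ be~$ny+o(n)$ in the first case and~$nz+o(n)$ in the second. For small~$\lambda>0$, choose~$x\succ x'\succ y'\succ y$ with~$x_2-x_2'=y_2'-y_2=\lambda$. Let~$Q$ be a rectangle with its top side through~$x'$ and its bottom side through~$y'$, wide enough to contain the level curve between them with a margin.

Let~$Z'$ be the total~$\nu^B$-weight of the free matchings of~$nQ$, with all boundary conditions allowed. The function~$c\mapsto B\cdot c-\sigma(c)$ has its unique maximum at~$c'$. By~(VP), at least half of~$Z'$ therefore comes from free matchings~$M'$ whose rescaled height is within~$o(1)$ of~$u_{c'}$, up to a constant.

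Take such an~$M'$, and a good matching~$M$ of~$\Lambda_n\setminus\{\bs,\ws\}$. The rectangle contains no monomer, so~$M\triangle M'$ contains a crossing path~$\gamma$ from~$nx'+o(n)$ to~$ny'+o(n)$. We include in~$\gamma$ the two edges by which it enters and leaves~$nQ$. Exchange~$M$ and~$M'$ along~$\gamma$. If an end edge of~$\gamma$ is thereby added to~$M$, discard it. This turns~$M'$ into another free matching. It turns~$M$ into a matching~$\widetilde M$ with two additional monomers: a white one~$\ws'$ at the start of~$\gamma$, and a black one~$\bs'$ at its end.

The product of the two weights changes by a bounded factor, and the height of~$M$ by a bounded amount. The original pair can be recovered from the new one and the end edges of~$\gamma$. Dividing by~$Z'$, we find that the total weight of the good matchings~$M$ is at most~$n^C$ times the total weight of the matchings~$\widetilde M$ obtained.

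By Lemma~\ref{lem:short}, each~$\widetilde M$ has a directed path from~$\bs$ to~$\ws'$ of length at most~$C\lambda n$. Switching along it removes these two monomers. This operation changes the weight by a factor at most~$e^{C\lambda n}$, and is at most~$e^{C\lambda n}$-to-one. In the first case, there is also such a path from~$\bs'$ to~$\ws$, disjoint from the previous one, and we switch along both. Up to the negligible contribution of matchings that are not good, the two cases give
\[
Z_n^B(\bs,\ws)\le e^{C\lambda n}Z_n^B,\qquad
Z_n^B(\bs,\ws)\le e^{C\lambda n}\max_{|\bs'-ny|\le C\lambda n}Z_n^B(\bs',\ws).
\]
We conclude by~\eqref{eq:gauge}, letting~$n\to\infty$ and then~$\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Gamma}]
For an interior current, a change of basis allows us to assume that~$x_2>y_2$. Let~$\bar c$ be the mean current on the strip between~$y$ and~$x$, and suppose that~$x-y\in\C_{\bar c}^\circ$. Apply Lemma~\ref{lem:exchange} with~$c'=\bar c+t(x-y)$ and let~$t\downarrow0$. By~\eqref{eq:kappa}, both of its inequalities hold with~$\kappa_{\bar c}(x-y)$ in place of~$B\cdot(x-y)$. This proves all claims but the last.

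If the current is not constant, some smaller strip has a mean current~$\bar c\in E\setminus\ZZ^2$. Then~$\C_{\bar c}$ is the upper half-plane, and~$\kappa_{\bar c}=-\infty$ by~(K2). Join~$x$ to~$y$ by at most three descending segments, one of which crosses exactly this smaller strip. Choose the other two so that the above condition holds for their own mean currents; this determines the third. Adding the bounds, none of which is~$+\infty$, gives~$\Gamma(x,y)=-\infty$.
\end{proof}

\section{Gibbs measures with a flat blow-down}\label{sec:spectral}

We now turn the bounds of Section~\ref{sec:monomer} into exact identities. The tools are gathered in Section~\ref{sub:tools}. Interior currents are treated in Section~\ref{sub:interior}, and boundary currents in Sections~\ref{sub:side} and~\ref{sub:lam}.

\subsection{Localization of the spectrum}\label{sub:tools}

Let~$S$ be a submonoid of~$\ZZ^m$, and let~$W\colon S\to(0,\infty)$ be submultiplicative. We identify elements of~$S$ with monomials, and set~$\|f\|_W=\sum_\alpha|f_\alpha|W(\alpha)$ for~$f\in\CC[S]$. A \emph{character} is a multiplicative map~$\chi\colon S\to\CC$ with~$\chi(0)=1$ and~$|\chi|\le W$. We extend it linearly to~$\CC[S]$.

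\begin{lem}\label{lem:gelfand}
Let~$g,P_1,\dots,P_l\in\CC[S]$. Assume that every character vanishing on~$P_1,\dots,P_l$ also vanishes on~$g$. Then for every~$\theta>0$ and all large~$k$, the polynomial~$g^k$ is congruent modulo~$P_1,\dots,P_l$ to some~$f\in\CC[S]$ with~$\|f\|_W\le\theta^k$.
\end{lem}

\begin{proof}
Consider the quotient of the Banach algebra~$\ell^1(S,W)$ by the closed ideal generated by the~$P_i$. In this quotient, $g$ has spectral radius zero. Apply Gelfand's formula and the density of~$\CC[S]$.
\end{proof}

Let~$\LL$ be a sublattice of~$\ZZ^2$. Laurent polynomials~$g=\sum g_x\tau^x$ act on functions on~$\LL$ by translation. The \emph{spectrum} of a bounded function is the support of its Fourier transform, a distribution on the dual torus.

\begin{lem}\label{lem:cutoff}
Let~$p_n\colon\LL\to[0,1]$ converge pointwise to~$p$. Assume that for every~$\theta>0$ there is~$k\ge1$ such that, for all~$K$,
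\begin{equation}\label{eq:small}
\limsup_n\max_{|x|\le Kn}|g^{kn}p_n(x)|^{1/n}\le\theta^k .
\end{equation}
Then the spectrum of~$p$ is contained in~$\{g=0\}$.
\end{lem}

\begin{proof}
Normalize~$g$ so that~$q=|g|^2\le1$ on the torus. Let~$\psi$ be a smooth function supported in~$\{g\ne0\}$, and choose an integer~$J$ with~$q\ge2/J$ on its support. For~$m=kn$, set
\[
\Theta=\sum_{j<m}\binom{Jm}{j}q^j(1-q)^{Jm-j}.
\]
This is a trigonometric polynomial of degree~$O(m)$ with values in~$[0,1]$. Its Fourier coefficients thus have~$\ell^1$-norm~$O(m)$, and its derivatives grow polynomially in~$m$. By Chernoff's bound, $\Theta\le e^{-m/4}$ on the support of~$\psi$. It follows that the Fourier coefficients of~$\psi\Theta$ tend to zero in~$\ell^1$, so that~$\psi\Theta p_n(0)\to0$.

On the other hand, $1-\Theta=g^m\Xi$, where~$\Xi$ has degree~$O(m)$ and coefficients of~$\ell^1$-norm at most~$C^m$, with~$C=C(g,J)$. Choose~$\theta<1/(2C)$. By~\eqref{eq:small}, $(1-\Theta)p_n(x)$ tends to zero uniformly for~$|x|\le n$. It is~$O(m)$ everywhere, and the Fourier coefficients of~$\psi$ decay rapidly. So~$\psi(1-\Theta)p_n(0)\to0$. Altogether~$\psi p(0)=0$, as required.
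\end{proof}

We will apply these lemmas to~$D_n=\Ks_n^{-1}-A^B$, for a suitable~$B$. Let monomials in the variables~$\zeta,\eta\in(\CC^*)^2$ act by
\[
\zeta^x\eta^yD_n(\bs,\ws)=D_n(\bs+x,\ws-y).
\]
We call~$x+y$ the \emph{offset} of this monomial. The translation of both vertices by~$x$ is~$\tau^x=\zeta^x\eta^{-x}$, which has offset zero.

Away from the boundary of~$\Lambda_n$, we have~$\Ks D_n=0$ and~$D_n\Ks=0$. Multiplying by the adjugate of~$\Ks(\zeta)$ shows that~$P(\zeta)D_n=P(\eta)D_n=0$ there. Write~$\equiv$ for congruence modulo~$P(\zeta)$ and~$P(\eta)$. Since~$L_n\to\infty$, a fixed congruence~$g^k\equiv f$ implies~$g^{kn}D_n=f^nD_n$ at all points within distance~$Kn$ of the origin, for~$n$ large.

Define~$\Gamma_D$ as in~\eqref{eq:Gamma}, with~$|D_n(\bs,\ws)|$ in place of the ratio of partition functions. Suppose that numbers~$W_\alpha>0$ are attached to the monomials of~$f=\sum f_\alpha\alpha$, in such a way that
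\begin{equation}\label{eq:W}
\Gamma_D(z+\bar x,z-\bar y)\le\sum_\alpha t_\alpha\log W_\alpha
\end{equation}
for every convex combination~$(\bar x,\bar y)=\sum t_\alpha\alpha$ of the exponents and every~$z$ in the real span of~$\LL$. Expanding~$f^n$ and using compactness, we get, for fixed~$\bs,\ws$ and all~$K$,
\begin{equation}\label{eq:estimate}
\limsup_n\max_{x\in\LL,\ |x|\le Kn}|\tau^xf^nD_n(\bs,\ws)|^{1/n}\le\sum_\alpha|f_\alpha|W_\alpha .
\end{equation}

\subsection{Interior currents}\label{sub:interior}

\begin{prop}\label{prop:interior}
If~$u_c$ is a blow-down of~$\mu$ with~$c\in N^\circ$, then~$\mu=\PP_c$.
\end{prop}

\begin{proof}
Choose~$B\in\B(c)$. By Proposition~\ref{prop:Gamma} and~(K4), we have~$\Gamma_D(x,y)\le\kappa_c(x-y)$ for~$x\ne y$. This extends to~$x=y$. Indeed, let~$V$ be the disc of radius~$\rho n$ around~$\bs$. The function~$\mathbf 1_VD_n(\cdot,\ws)$ is the image under~$A^B$ of~$\Ks(\mathbf 1_VD_n(\cdot,\ws))$, which is supported near~$\partial V$. This gives~$\Gamma_D(x,x)\le C\rho$ for every~$\rho>0$.

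Fix a finite set of edges. Let~$p_n(x)$ and~$p(x)$ be the probabilities, under~$\mu_n$ and~$\mu$, that its translate by~$x$ is occupied. By~\eqref{eq:det}, for~$|x|=O(n)$ the function~$p_n$ is a constant plus a fixed linear combination of products~$\prod_{i=1}^jD_n(\bs_i+x,\ws_i+x)$.

For such a product, use~$j$ pairs of variables~$(\zeta^{(i)},\eta^{(i)})$. Take~$S=\ZZ^{4j}$, and let~$W$ be the product over~$i$ of~$\exp\kappa_c$ evaluated at the~$i$-th offset. A character is then a point of~$(\CC^*)^{4j}$ with
\[
\log|\zeta^{(i)}|=\log|\eta^{(i)}|\in\B(c)\qquad\text{for all }i.
\]
If it annihilates all the~$P(\zeta^{(i)})$ and~$P(\eta^{(i)})$, then by~(K3) the ratios~$\zeta^{(i)}/\eta^{(i)}$ lie in a fixed finite set. So does the value of the simultaneous translation~$\tau=\prod_i\zeta^{(i)}/\eta^{(i)}$.

Let~$g$ be a non-zero polynomial in one coordinate of~$\tau$, vanishing at~$1$ and at all these values. Lemma~\ref{lem:gelfand} and~\eqref{eq:estimate}, applied with~$j$ pairs of variables, give~\eqref{eq:small} for~$\LL=\ZZ^2$. Doing this for both coordinates, Lemma~\ref{lem:cutoff} shows that~$p$ has finite spectrum. Being bounded, $p$ is a trigonometric polynomial.

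Consequently, the Ces\`aro averages of the translates of~$\mu$ converge to a translation invariant Gibbs measure~$\bar\mu$. The increments of~$\bar h$ are trigonometric polynomials, so~$\bar h$ is linear up to a bounded function. Its linear part must be~$u_c$. By Lemma~\ref{lem:blow}, the second moment of~$h(x)-h(0)-u_c(x)$ under~$\bar\mu$ is~$O(|x|)$. All ergodic components of~$\bar\mu$ thus have current~$c$, and~$\bar\mu=\PP_c$ by~(K4).

Finally, let~$\hat p(\vartheta)$ be the coefficient of a non-zero frequency~$\vartheta$ in~$p$. Let~$X_L$ be the average over~$x\in[0,L)^2$ of~$e^{-i\vartheta\cdot x}$ times the indicator of the translated pattern. Under every translate of~$\mu$, the mean of~$X_L$ has modulus~$|\hat p(\vartheta)|+o(1)$, uniformly as~$L\to\infty$. By Jensen's inequality,
\[
|\hat p(\vartheta)|^2\le\mathbb E_{\bar\mu}|X_L|^2+o(1).
\]
The right-hand side tends to zero since~$\PP_c$ is mixing. So~$p$ is constant, and~$\mu=\bar\mu=\PP_c$.
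\end{proof}

\subsection{Boundary currents}\label{sub:side}

We now assume that the current of~$u$ lies in a side~$E$. If it is constant near the origin, we replace~$u$ by its blow-up at the origin. This is again a blow-down of~$\mu$, and it is linear. For an edge~$\es$, let~$p_\es(x)$ be the probability under~$\mu$ that~$\es+x$ is occupied.

\begin{prop}\label{prop:side}
If~$u=u_c$ for a corner~$c=E\cap E'$, then~$(\tau^{2d_E}-1)(\tau^{2d_{E'}}-1)p_\es=0$ for all edges~$\es$. In all other cases, $(\tau^{2d_E}-1)p_\es=0$ for all~$\es$.
\end{prop}

\begin{proof}
Choose~$B$ in the interior of~$\B(c_0)$, for an endpoint~$c_0$ of~$E$. Letting~$\zeta_2\to0$ in the Fourier integral shows that~$A^B(\bs,\ws)=0$ when the second coordinate of~$\bs-\ws$ is large. Hence~$\Gamma_D(x,y)\le\Gamma(x,y)$ whenever~$x_2>y_2$. By~\eqref{eq:det}, the probability of~$\es+x$ under~$\mu_n$ is a constant plus a multiple of~$D_n(\bs+x,\ws+x)$, where~$\es=\ws\bs$.

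Multiplying~$P$ by a monomial, write~$P=P_E(\zeta_1)+\zeta_2\widetilde P(\zeta)$. Here~$P_E$ is a polynomial with~$P_E(0)\ne0$, and~$\widetilde P$ has no negative power of~$\zeta_2$. Set~$\tau_1=\zeta_1/\eta_1$, and let~$R_E(\tau_1)$ be the resultant of~$P_E(\tau_1\eta_1)$ and~$P_E(\eta_1)$ with respect to~$\eta_1$. Its zeros are the ratios of roots of~$P_E$, which are real by~(K3). So the zeros of
\[
g_E=(\tau_1^2-1)R_E(\tau_1)
\]
on the unit circle are~$\pm1$. The resultant is a combination of~$P_E(\zeta_1)$ and~$P_E(\eta_1)$ with coefficients in~$\CC[\tau_1,\eta_1]$. Therefore
\begin{equation}\label{eq:res}
g_E\equiv f_++f_-,\qquad f_+\in\zeta_2\mathcal O,\quad f_-\in\eta_2\mathcal O,\qquad\mathcal O=\CC[\zeta_1^{\pm1},\eta_1^{\pm1},\zeta_2,\eta_2].
\end{equation}
All offsets in~$f_\pm$ have positive second coordinate, and lie in the cone of~$N$ at the left endpoint of~$E$. Symmetrically, there is such a congruence adapted to the right endpoint.

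\medskip
\emph{First case: $u=u_c$ with~$\B(c)\ne\emptyset$.} Let~$g$ be the product of the~$g_E$ over the one or two sides containing~$c$. By~\eqref{eq:res}, $g\equiv f_1$ for some~$f_1$ whose offsets all lie in the open cone~$\C_c^\circ$. Let~$S$ be the monoid of monomials with offset in~$\C_c$, and let~$W$ be~$\exp\kappa_c$ of the offset. Suitable monomial multiples of~$P(\zeta)$ and~$P(\eta)$ belong to~$\CC[S]$.

Consider a character~$\chi$ vanishing on both. It sends each~$\tau^x$ to the unit circle, and it is non-zero exactly on the monomials whose offset lies in some face of~$\C_c$. There are three possibilities.
\begin{itemize}
\item The face is~$\{0\}$, so~$c$ is a corner. This is impossible, since the coefficient of~$P$ at~$c$ is non-zero.
\item The face is parallel to a side~$E$. Then~$\chi(\zeta^{d_E})$ and~$\chi(\eta^{d_E})$ are roots of~$P_E$, hence real. So~$\chi(\tau^{d_E})=\pm1$.
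\item The face is~$\C_c$. Then~$\chi$ is a pair~$(\zeta,\eta)$ of zeros of~$P$ with~$\log|\zeta|=\log|\eta|\in\B(c)$. These are real by~(K3), so~$\chi(\tau^x)=\pm1$ for all~$x$.
\end{itemize}
Thus~$\chi(g)=0$. By Lemma~\ref{lem:gelfand}, $g^{k-1}\equiv f_0$ with~$\|f_0\|_W^{1/k}$ arbitrarily small. Then~$g^k\equiv f_0f_1$, and the offsets of~$f_0f_1$ lie in~$\C_c^\circ$. Proposition~\ref{prop:Gamma} and the convexity of~$\kappa_c$ give~\eqref{eq:W}. So~\eqref{eq:small} holds for~$\LL=\ZZ^2$.

\medskip
\emph{Second case: all other~$u$.} We take~$\LL=\ZZ\times\{0\}$ and~$g=g_E$. On any strip containing the origin in its interior, the current is either non-constant, or a constant~$c$ with~$\B(c)=\emptyset$. By Proposition~\ref{prop:Gamma},
\begin{equation}\label{eq:deep}
\Gamma_D(x,y)=-\infty\qquad\text{whenever }x_2>0>y_2 .
\end{equation}
It remains to deal with the monomials that move only one of the two vertices vertically.

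Suppose first that the current is a constant~$c_+$ with~$\B(c_+)\ne\emptyset$ on some strip~$\{0<x_2<a\}$. By Proposition~\ref{prop:Gamma}, we have~$\Gamma_D(x,y)\le\kappa_{c_+}(x-y)$ whenever~$y_2=0$ and~$x-y\in\C_{c_+}^\circ$. By symmetry, assume that~$c_+$ is not the right endpoint of~$E$.

Let~$S$ be the monoid of monomials without~$\eta_2$ and with offset in~$\C_{c_+}$, and let~$W$ be~$\exp\kappa_{c_+}$ of the offset. Let~$\chi$ be a character vanishing on~$P(\zeta)$ and on~$P_E(\eta_1)$. Then~$\chi(\eta_1)$ is a non-zero real number, and~$|\chi(\tau_1)|=1$. The face supporting~$\chi$ is therefore the horizontal face or the whole cone. In both cases~$\chi(\zeta_1)$ is real, as above, so~$\chi(g)=0$. By Lemma~\ref{lem:gelfand}, $g^{k-1}$ is congruent modulo~$P(\zeta)$ and~$P_E(\eta_1)$ to a polynomial~$f_0\in\CC[S]$ with~$\|f_0\|_W^{1/k}$ arbitrarily small.

Next, delete from~$f_+$ the monomials containing~$\eta_2$, and multiply by a high power of~$1-P_E(\eta_1)/P_E(0)$. As this factor is divisible by~$\eta_1$, we obtain a fixed polynomial~$f_1\in\CC[S]$ with offsets in~$\C_{c_+}^\circ$. Since~$P_E(\eta_1)\equiv-\eta_2\widetilde P(\eta)$, we get
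\[
g^{k-1}f_+\equiv F_+,\qquad F_+\in f_0f_1+\zeta_2\eta_2\mathcal O .
\]
Give the monomials of~$f_0f_1$ their weight~$W$, and the other monomials of~$F_+$ an arbitrarily small weight.

If there is no such current~$c_+$, then~$\Gamma_D(x,y)=-\infty$ whenever~$x_2>0=y_2$. In that case we set~$F_+=g^{k-1}f_+$ and give all its monomials an arbitrarily small weight. In the same way, using the strips below the origin and exchanging~$\zeta$ and~$\eta$, we construct~$F_-\equiv g^{k-1}f_-$.

We now have~$g^k\equiv F_++F_-$, and the total weight of this polynomial can be made smaller than~$\theta^k$. Consider a convex combination of its exponents. If it involves both~$\zeta_2$ and~$\eta_2$, then~\eqref{eq:W} holds by~\eqref{eq:deep}. Otherwise, it only uses monomials of~$F_+$ without~$\eta_2$, or only monomials of~$F_-$ without~$\zeta_2$. Then~\eqref{eq:W} holds by the choice of the weights. So~\eqref{eq:small} holds in this case too.

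\medskip
\emph{Conclusion.} Let~$T$ be the operator in the statement. By Lemma~\ref{lem:cutoff}, the spectrum of~$p_\es$ lies in~$\{T=0\}$; in the second case, this applies to its restriction to each horizontal line. A distribution on a torus has finite order, so~$T^jp_\es=0$ for some~$j$. A bounded sequence with vanishing~$j$-th differences is constant. Applying this to each factor of~$T$ gives~$Tp_\es=0$.
\end{proof}

\subsection{Lamination}\label{sub:lam}

\begin{prop}\label{prop:lam}
Assume that~$r\ge4$, and that~$\mu$ has a blow-down with current in a side of~$N$. Then~$\mu$ is the Dirac mass at a laminated configuration.
\end{prop}

\begin{proof}
It suffices to find a side~$E$ such that~$p_\es\equiv0$ for all~$\es\in\D_E$. Indeed, the configuration is then almost surely laminated. The state of each zig-zag path is a tail variable, hence deterministic.

Let~$E$ be any side containing the current of~$u$, and let~$\es\in\D_E$. The function~$u$ is extremal in the direction~$d_E$. By the second point of Lemma~\ref{lem:defect}, along the sequence defining~$u$ we have
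\begin{equation}\label{eq:line}
\frac1n\sum_{|j|\le n}p_\es(x+2jd_E)\longrightarrow0\qquad\text{for every }x\in\ZZ^2 .
\end{equation}
If~$p_\es$ is~$2d_E$-periodic, it therefore vanishes. By Proposition~\ref{prop:side}, we are left with the case where~$u=u_c$ for a corner~$c=E\cap E'$.

Let~$d$ and~$d'$ be the primitive vectors along~$E$ and~$E'$ that generate~$\C_c$, labelled so that~$(d,d')$ is positively oriented. We draw~$d$ horizontally and~$d'$ vertically. For every edge~$\es$,
\begin{equation}\label{eq:add}
p_\es(x+2jd+2j'd')=p_\es(x+2jd)+p_\es(x+2j'd')-p_\es(x).
\end{equation}
Average over~$j$ or~$j'$ and use~\eqref{eq:line}. We find that~$p_\es$ is~$2d'$-periodic for~$\es\in\D_E$, and~$2d$-periodic for~$\es\in\D_{E'}$. Hence it vanishes for~$\es\in\D_E\cap\D_{E'}$. Since~$r\ge4$, there is a corner~$c^*$ outside~$E\cup E'$. By~(B2), some edge~$\es^*$ of~$M_{c^*}$ lies in~$\D_E\cap\D_{E'}$. All its translates have probability zero.

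Suppose that some~$\es\in\D_E$ and some~$\es'\in\D_{E'}$ have probabilities~$\beta>0$ and~$\beta'>0$. We will show that a translate of~$\es^*$ can be inserted by a finite modification, with positive probability. This contradicts the Gibbs property, and so proves the proposition.

For a matching~$M$, set~$\phi_M=h_M-h_{M_c}$. These functions include the integer constants, and are stable under maxima, minima and the addition of integers. They are non-decreasing leftwards along the horizontal dual paths of Lemma~\ref{lem:defect}, and upwards along the vertical ones. Let~$\phi^*,\phi^E,\phi^{E'}$ be the functions associated with~$M_{c^*}$ and with the other endpoints of~$E$ and~$E'$. Normalize~$\phi^*$ to take the values~$0$ and~$1$ on the two sides of~$\es^*$. For a large integer~$C$, the function
\[
\phi'=\max\bigl(0,\min(1,\phi^*,\phi^E+C,\phi^{E'}+C)\bigr)
\]
still takes the values~$0$ and~$1$ there. It vanishes at all faces far enough below~$\es^*$, and at all faces far enough to its right.

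For large~$j$ and~$j'$, consider the vertical dual path through~$\es'+2jd$ and the horizontal dual path through~$\es-2j'd'$. They meet at a face~$X$, which is the translate of a fixed face by~$2jd-2j'd'$. Translate~$\es^*$ and~$\phi'$ to a fixed position above and to the left of~$X$, so that~$\phi'$ vanishes on both paths. Consider the event that the random matching~$\omega$
\begin{itemize}
\item[(a)] contains~$\es'+2jd$ and~$\es-2j'd'$;
\item[(b)] agrees with~$M_c$ on a square of fixed size containing~$X$ and~$\es^*$.
\end{itemize}

We first check that this event has positive probability for suitable~$j,j'$. Let~$\Phi(j,j')$ be the expected number of dimers outside~$M_c$ that touch the square. Since~$u=u_c$, the mean edge frequencies at scale~$n$ converge to the only fractional matching of current~$c$, namely~$M_c$. So~$\liminf_{j,j'\to\infty}\Phi=0$. By~\eqref{eq:add}, $\Phi$ is the sum of a function of~$j$ and a function of~$j'$. There is thus a large~$j$ with~$\liminf_{j'}\Phi(j,j')<\beta\beta'$. For this fixed~$j$, tail triviality shows that the probability of~(a) tends to~$\beta\beta'$ as~$j'\to\infty$. This gives the claim.

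On this event, set~$k=\phi_\omega(X)$. We have~$\phi_\omega\ge k$ on the two half-paths going up and left from~$X$. Beyond the two dimers in~(a), we have~$\phi_\omega\ge k+1$. From a face beyond the first dimer, follow a horizontal dual path leftwards. From a face beyond the second, follow a vertical dual path upwards. On these two paths, $\phi_\omega\ge k+1$ by monotonicity. The four paths form a circuit around~$\es^*$ on which~$\phi_\omega\ge k+\phi'$.

We can therefore replace~$\phi_\omega$ by~$\max(\phi_\omega,k+\phi')$ inside this circuit. This is a finite modification of~$\omega$, and by~(b) it contains~$\es^*$.
\end{proof}

\section{Proof of the main results, and perspectives}\label{sec:end}

We assemble the classification in Section~\ref{sub:proofs}, and prove that it fails for triangles and quadrilaterals in Section~\ref{sub:sharp}. Section~\ref{sub:open} states what is left open.

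\subsection{The classification}\label{sub:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main} for~$r\ge5$]
By Proposition~\ref{prop:flat}, an extremal Gibbs measure has a flat blow-down. By Propositions~\ref{prop:interior} and~\ref{prop:lam}, it is of type~(i) or~(ii).

Conversely, the Dirac mass at a laminated configuration is a Gibbs measure by the third point of Lemma~\ref{lem:defect}, and it is clearly extremal. Under~$\PP_c$, the ergodic theorem gives~$h(x)-h(0)=u_c(x)+o(|x|)$ almost surely. So almost every extremal component of~$\PP_c$ has the blow-down~$u_c$, and equals~$\PP_c$ by Proposition~\ref{prop:interior}. Hence~$\PP_c$ is extremal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Propositions~\ref{prop:flat} and~\ref{prop:interior}, $\mu$ has a blow-down~$u$ with current in~$\partial N$ almost everywhere. If~$r=4$, then~$u$ is a saddle cone or flat, and Proposition~\ref{prop:lam} gives the second point.

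Fix a side~$E$. A flippable face carries a dimer of~$\D_E$. Otherwise, $\eps_E$ would vanish on its whole boundary, giving a cycle outside~$\D_E$, which~(B1) forbids. The sum of~$\eps_E$ over the dimers in a square of side~$\ell$ with mean current~$\bar c$ is
\[
\ell^2\bigl(n_E\cdot\bar c-\min_{c\in N}n_E\cdot c\bigr)+O(\ell).
\]
Optimizing over~$E$, the density of flippable faces in this square is at most~$C\operatorname{dist}(\bar c,\partial N)+O(1/\ell)$. Cut~$[-n,n]^2$ into squares of side~$\delta n$, and let~$n\to\infty$ and then~$\delta\to0$. By Lebesgue's differentiation theorem, the expected density of flippable faces tends to zero along the sequence defining~$u$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{Triangles and quadrilaterals}\label{sub:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:main} for~$r\le4$]
Let~$p_1,\dots,p_4$ be the corners of~$\Delta$ in cyclic order, with~$p_4=p_1$ if~$r=3$. The identity~\eqref{eq:saddle} holds in both cases, and defines a function~$v$. Every corner is the gradient of~$v$ on an open sector. At the origin, $v$ has forward rays with faces~$[p_1,p_2]$ and~$[p_3,p_4]$, and backward rays with faces~$[p_2,p_3]$ and~$[p_4,p_1]$.

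Let~$h_i$ be the height function of the corner matching of slope~$p_i$. Let~$\omega$ be the matching with height function
\[
\max\bigl(\min(h_1,h_2),\min(h_3,h_4)\bigr)=v+O(1).
\]
Suppose that~$M$ agrees with~$\omega$ outside a finite set. Apply~\eqref{eq:lip} between a given face and distant points of the four rays, as in~\eqref{eq:bus}. By~\eqref{eq:saddle}, this gives~$|h_M-v|\le C$, with~$C$ independent of~$M$.

Any subsequential limit of the Boltzmann measures on large boxes with boundary condition~$\omega$ is a Gibbs measure. Under this measure, $h-v$ is almost surely bounded, so the same holds under almost every extremal component. Since~$v$ is not flat, these components are neither of type~(i) nor of type~(ii).
\end{proof}

\subsection{What remains open}\label{sub:open}

For~$r\le4$, Theorem~\ref{thm:all} locates the additional extremal measures at the macroscopic level, but does not list them. Describing them for arbitrary periodic weights, in terms of the spectral curve, is a natural problem.

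Our argument also uses the periodicity of the weighted graph, both in the variational principle and in Section~\ref{sec:spectral}. The question of~\cite{BCdT} for non-periodic minimal graphs is therefore not settled here. Theorem~\ref{thm:main} suggests that its answer depends on the number of asymptotic directions of the train-tracks.

\end{document}
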